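\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{thm-restate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\AND}{\mathrm{AND}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\calF}{\mathcal{F}}

\title{A Dichotomy for Polynomial-Size CSP Sparsification\\ over Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
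Khanna, Putterman and Sudan (STOC 2025) showed that predicates given by degree $d$ polynomials over an Abelian group have sparsifiers of size $\widetilde O(n^d)$, and they classified the symmetric Boolean predicates with near-linear sparsifiers. They left the larger sizes open, and singled out one predicate as a barrier: the one that fails exactly when the Hamming weight is $0$ or $1$ modulo $6$.

We determine when sparsifiers of polynomial size exist, with an exponent that does not depend on the arity, for (1) all eventually periodic symmetric predicates, and (2) all predicates that test whether a product in a fixed finite group avoids a fixed subset. In both settings the polynomial method is complete: the exponent is bounded if and only if the degree is bounded, and we give an explicit criterion for this. When the criterion fails, some instances require $n^{(\log n)^{\Omega(1)}}$ constraints. The modulo $6$ predicate falls on the hard side, although it has no projection to an AND of three variables. The same criterion governs polynomial compression of the associated satisfiability problems. It also determines, for every modulus and every list of allowed residues, whether set systems with restricted intersections have polynomial size. For example, two residues modulo $6$ already permit superpolynomial families.

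Our main tool is a new construction of low-degree polynomials. For any fixed $h$ primes, we color the nonzero points of $\{0,1\}^k$ with $h$ colors so that, for each $i$, giving the origin color $i$ makes every color class a polynomial of degree $k^{1-\Omega(1)}$ modulo the $i$th prime.
\end{abstract}

\section{Introduction}

We ask which families of constraints can be sparsified to polynomial size no matter how many variables each constraint reads. We answer this for constraints defined by modular counting and, more generally, by products in a finite group. We first fix the model, then explain where the question comes from and state the results.

\subsection{CSP sparsification}

An instance $\Phi$ on $n$ Boolean variables is a list of positively weighted constraints. Each constraint applies a predicate $P:\zo^r\to\zo$ to a tuple of variables. If all constraints use the same $P$, then $\Phi$ is an instance of $\CSP(P)$. Let $\Phi(a)$ be the total weight of the constraints satisfied by the assignment $a$. Following Kogan and Krauthgamer~\cite{KK15}, an \emph{$\eps$-sparsifier} is a reweighted subset $\hat\Phi$ of the constraints with $\hat\Phi(a)\in(1\pm\eps)\Phi(a)$ for every $a$. The cut sparsifiers of Bencz\'ur and Karger~\cite{BK96} are the case $P=x_1\oplus x_2$.

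\begin{definition}
The \emph{exponent} $e(P)$ is the infimum of all $c\geq 0$ such that every instance of $\CSP(P)$ on $n$ variables has a $\frac12$-sparsifier with $O_P(n^c)$ constraints. A family of predicates is \emph{polynomially sparsifiable} if its exponents are bounded.
\end{definition}

All our lower bounds come from \emph{diagonal} instances, in which every constraint is the only satisfied constraint under some assignment. No constraint of such an instance can be dropped, for any $\eps<1$. Up to complementing the predicate, these are the non-redundant instances of~\cite{BCK20}.

\subsection{Motivation}

Trivially $e(P)\le r$, which says little when constraints are wide. Wide constraints arise, for example, in hypergraphs where the cost of splitting a hyperedge depends on how many of its vertices lie on one side of the cut~\cite{VBK22}. Some such rules are cheap at every arity: ordinary hypergraph cuts have exponent $1$~\cite{CKN20}. Others are not, since $e(\AND_r)=r$.

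Khanna, Putterman and Sudan~\cite{KPS25} studied this question with one tool for each direction. Say that $P$ is a \emph{degree $d$ polynomial over an Abelian group $A$} if some $Q$ of degree at most $d$, with coefficients in $A$, satisfies $P(x)=1\Leftrightarrow Q(x)\neq0$. They proved that such predicates have $e(P)\le d$. On the other hand, $e(P)\ge c$ if $P$ has a \emph{projection} to $\AND_c$, that is, if substituting literals and constants turns $P$ into $\AND_c$. For symmetric predicates, the two tools decide near-linear sparsifiability. To show that something is missing at larger sizes, they considered
\begin{equation}\label{eq:six}
P^{(6)}_r(x)=\one\big[\,x_1+\dots+x_r\not\equiv 0,1 \pmod 6\,\big].
\end{equation}
It has no projection to $\AND_3$, yet no quadratic polynomial appears to represent it~\cite[Appendix E]{KPS25}. Thus either a new kind of sparsifier or a new kind of lower bound was needed.

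Brakensiek and Guruswami~\cite{BG25} later showed that sparsifier size is determined, up to polylogarithmic factors, by non-redundancy, or by chain length for weighted instances. Evaluating these quantities has proved difficult. Exponents need not be integers~\cite{BG25,BGJLW25}, even for Boolean predicates~\cite{BCG26}. The classifications of Boolean predicates of arity $4$~\cite{BGP26} and of symmetric predicates of arity $5$~\cite{SV26} each leave cases open.

For modular predicates of unbounded arity, two extremes follow from classical work. Prime power moduli give polynomials of bounded degree. For composite moduli, the polynomials of Barrington, Beigel and Rudich~\cite{BBR94} and the set systems of Grolmusz~\cite{Gro00} give superpolynomial lower bounds when sufficiently many residues are unsatisfying. Modulo $6$ they need three such residues, so they do not apply to~\eqref{eq:six}.

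\subsection{Our Results}

\paragraph{Symmetric Predicates}
For $W\subseteq\N=\{0,1,\dots\}$, let $P_{W,r}(x)=\one[\,|x|\notin W\,]$ on $\zo^r$, where $|x|$ is the Hamming weight. The set $W$ is \emph{eventually periodic} with \emph{tail} $Z\subseteq\Z_m$, where $m\ge2$, if there is a $T\in\N$ such that $w\in W\Leftrightarrow (w\bmod m)\in Z$ for all $w\ge T$. Write $\Z_m=\Z_{q_1}\times\dots\times\Z_{q_h}$ with the $q_i$ powers of distinct primes. We call $Z$ a \emph{product set} if $Z=Z_1\times\dots\times Z_h$ for some $Z_i\subseteq\Z_{q_i}$.

\begin{restatable}{theorem}{thmsym}\label{thm:sym}
Let $W$ be eventually periodic with tail $Z\subseteq\Z_m$. The following are equivalent.
\begin{enumerate}
\item[(a)] The family $\{P_{W,r}\}_{r\ge1}$ is polynomially sparsifiable.
\item[(b)] For some $d$, every $P_{W,r}$ is a degree $d$ polynomial over a finite Abelian group.
\item[(c)] $Z$ is a product set, and $W$ contains every $w\in\N$ with $(w\bmod m)\in Z$.
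\end{enumerate}
If they fail, then $e(P_{W,r})\ge(\log r)^{\gamma}$ for some $\gamma>0$ and all large $r$.
\end{restatable}

In $\Z_2\times\Z_3$ the residues $0$ and $1$ are $(0,0)$ and $(1,1)$, which do not form a product set. So the missing ingredient for~\eqref{eq:six} was a lower bound.

\begin{restatable}{corollary}{corsix}\label{cor:six}
$e(P^{(6)}_r)=\Omega\big((\log r/\log\log r)^{1/4}\big)$.
\end{restatable}

A symmetric predicate with no projection to $\AND_2$ has exponent at most $1$~\cite{KPS25}. Corollary~\ref{cor:six} shows that excluding $\AND_3$ instead gives no bound at all.

\paragraph{Predicates over Finite Groups}
Let $G$ be a finite group and $Z\subseteq G$. A \emph{$(G,Z)$-predicate} is any predicate of the form
\[
P(x)=\one\big[\,g_0\,g_1^{x_1}\cdots g_r^{x_r}\notin Z\,\big],\qquad g_0,\dots,g_r\in G .
\]
The affine predicates of~\cite{KPS25} are the case $Z=\{1\}$. Linear codes~\cite{KPS24} arise when, in addition, $G$ is the additive group of a field.

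\begin{definition}
The set $Z$ is \emph{separable} if for every $t\in G\setminus Z$ there are a prime $p$ and a homomorphism $\varphi$ from $G$ onto a $p$-group such that $\varphi(t)\notin\varphi(Z)$. The trivial group counts as a $p$-group.
\end{definition}

For $G=\Z_m$ the separable sets are exactly the product sets. Our main theorem is the following.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
Fix a finite group $G$ and a set $Z\subseteq G$.
\begin{enumerate}
\item If $Z$ is separable, there is a $d$ such that all $(G,Z)$-predicates are degree $d$ polynomials over one finite Abelian group. Every instance on $n$ variables whose constraints are $(G,Z)$-predicates, of any arities, has an $\eps$-sparsifier of size $\widetilde O(n^d/\eps^2)$. It can be found in randomized polynomial time.
\item If $Z$ is not separable, there is a $\gamma>0$ such that, for all large $r$, some $(G,Z)$-predicate of arity $r$ has exponent at least $(\log r)^\gamma$. Moreover, for all large $n$, some $(G,Z)$-predicate has a diagonal instance on $n$ variables with at least $n^{(\log n)^\gamma}$ constraints, none of which repeats a variable.
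\end{enumerate}
\end{restatable}

For affine predicates,~\cite{KPS25} proved that the exponent is at most $1$ over Abelian groups and reaches $2$ over every other group. A short additional argument gives the exact value.

\begin{restatable}{theorem}{thmclass}\label{thm:class}
Let $G$ be a nontrivial finite group. The supremum of $e(P)$ over all $(G,\{1\})$-predicates is the nilpotency class of $G$, and is infinite if $G$ is not nilpotent.
\end{restatable}

\paragraph{Set Systems and Compression}
Let $L\subseteq\Z_m$ and $t\in\Z_m\setminus L$. A \emph{$(t,L)$-system} is a family of subsets of $[n]$ whose sizes are $t$ modulo $m$ and whose pairwise intersection sizes lie in $L$ modulo $m$. Such families have polynomial size when $m$ is a prime power~\cite{FW81,BFKS01}. Grolmusz~\cite{Gro00} (see also~\cite{Kut02}) built superpolynomial families when $m$ has $h\ge2$ prime factors, with a particular list of $2^h-1$ residues. We settle every list.

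\begin{restatable}{theorem}{thmsets}\label{thm:sets}
Fix $m\ge2$, $L\subseteq\Z_m$ and $t\in\Z_m\setminus L$. If there is a prime power $q\mid m$ such that no element of $L$ is congruent to $t$ modulo $q$, then every $(t,L)$-system has size $O(n^{q-1})$. Otherwise there are uniform $(t,L)$-systems of size at least $n^{(\log n)^\gamma}$, for some $\gamma>0$ and all large $n$.
\end{restatable}

For $m=6$ and $t=0$, Grolmusz's list is $\{1,3,4\}$. By Theorem~\ref{thm:sets}, the list $\{3,4\}$ suffices, while a single residue never does. We know of no earlier superpolynomial construction with two residues. Finally, Theorem~\ref{thm:kernel} shows that, unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$, separability also decides which of the associated satisfiability problems can be compressed to $\mathrm{poly}(n)$ bits.

\subsection{Technical Theorems}

For $f:\zo^k\to\F_p$, let $\deg_p f$ be the degree of its multilinear expansion. A Boolean function has such a degree for every prime $p$. For a coloring $\chi:\zo^k\to[h]$, let $\deg_p\chi$ be the largest $\deg_p$ of the indicator of a color class. The new lower bounds rest on the following statement.

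\begin{restatable}{theorem}{thmcolor}\label{thm:color}
Fix distinct primes $p_1,\dots,p_h$. There is a constant $C$ such that for every integer $b\ge2$, with $k=b^{h^2+1}$, there is a coloring $\chi:\zo^k\setminus\{0\}\to[h]$ with the following property. If $\chi_i$ is the extension of $\chi$ with $\chi_i(0)=i$, then
\[
\deg_{p_i}\chi_i\le Ck/b\qquad\text{for every } i\in[h].
\]
\end{restatable}

For the primes $2$ and $3$, this gives two Boolean functions that differ at exactly one point, where one has degree $O(k^{4/5})$ over $\F_2$ and the other has degree $O(k^{4/5})$ over $\F_3$. Over a single field, one of two such functions must have degree $k$.

\subsection{Conclusions}

Within the families considered here, bounded degree over an Abelian group is the only source of polynomial sparsifiability. Several questions remain. Apart from Theorem~\ref{thm:class}, we do not find the exact exponent on the polynomial side. Our lower bounds are asymptotic in the arity, so they do not determine $e(P^{(6)}_r)$ for small $r$, and we have no matching upper bound for large $r$. We also do not know whether (a) and (b) of Theorem~\ref{thm:sym} are equivalent for sets $W$ that are not eventually periodic, such as the squares.

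\paragraph{Organization:}
Section~\ref{sec:overview} explains the construction informally, and Section~\ref{sec:prelim} lists the facts we use. Section~\ref{sec:color} proves Theorem~\ref{thm:color}. Section~\ref{sec:lower} turns it into hard instances. Section~\ref{sec:upper} gives the upper bounds and completes Theorems~\ref{thm:main} and~\ref{thm:class}. Section~\ref{sec:sym} treats symmetric predicates, and Section~\ref{sec:apps} treats set systems and compression.

\section{A Detailed Overview of Techniques}\label{sec:overview}

\subsection{Previous work on composite moduli}

Suppose $P$ becomes $\AND_k$ when each argument is replaced by a function of at most $d$ of the $k$ variables. Then $e(P)\ge k/d$. This lifting underlies Grolmusz's set systems~\cite{Gro00} and was developed for CSPs in~\cite{BG25,BGJLW25}. For~\eqref{eq:six}, it asks for a polynomial modulo $6$ of degree $o(k)$ that takes values in $\{0,1\}$ everywhere on the cube except at one point.

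Barrington, Beigel and Rudich~\cite{BBR94} found Boolean functions $U$ and $V$ with $U\vee V=\OR_k$, where $\deg_3U$ and $\deg_2V$ are $O(\sqrt k)$. They test whether $|x|$ is nonzero modulo a power of $3$ and a power of $2$, each exceeding $\sqrt k$. Away from the origin, the pair $(U,V)$ takes three values. We must get down to two, so we need $U$ and $V$ to have \emph{disjoint} supports. The obvious repair replaces $V$ by $V(1-U)$. It fails because $U$ has large degree over $\F_2$.

\subsection{Making two primes agree}

Call the primes $p$ and $q$. Cut $x$ into blocks, and apply $U$ and $V$ to each block to obtain bit strings $u$ and $v$. Then $x=0$ exactly when $u=v=0$. If the blocks are long, \emph{every} function of $u$ has degree $o(k)$ over $\F_p$, and every function of $v$ has degree $o(k)$ over $\F_q$. Each field can also use the other string, but only in monomials that involve a small fraction of its bits.

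We therefore want a Boolean matrix, with rows indexed by $u$ and columns by $v$, with three properties. Each column should have low degree over $\F_q$. Each row $u\neq0$ should have low degree over $\F_p$. The row $u=0$ should be $\OR(v)$. Flipping the entry $(0,0)$ then makes that row constant, so that all rows have low degree over $\F_p$.

To build the matrix, write $\OR(v)=\sum_\theta\lambda_\theta f_\theta(v)$ over $\F_q$, where the $f_\theta$ are Boolean functions of very low degree over $\F_p$. The sum has many terms. Index them by points $\theta$ of an extension field of $\F_q$, read $u$ as the coefficients of a polynomial of degree less than $b$, and keep only the terms indexed by its roots. Row $u$ records whether the remaining sum is nonzero. For $u=0$ every term survives. For $u\ne0$ fewer than $b$ survive, so the row is cheap over $\F_p$. Testing one root involves only a $1/b$ fraction as many linear equations as $u$ has bits, so the columns are cheap over $\F_q$. These tests are a Reed--Solomon version of the probabilistic polynomials of Razborov and Smolensky~\cite{Raz87,Smo87}.

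\subsection{More primes}

The residues $\{0,1\}$ modulo $30$ already call for a Boolean function of low degree over two fields at once. We obtain such functions from trees that devote one level to each prime. A saving in degree at one level is a saving for the whole tree. We then add primes one at a time, placing the previous coloring in the row $u=0$.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$. We write $y^I=\prod_{i\in I}y_i$, with $y^\emptyset=1$. Negating variables does not change degrees. Implied constants may depend on the fixed groups and primes, but never on $b$.

\begin{fact}\label{fact:compose}
Let $f_1,\dots,f_s$ be Boolean functions and $F:\zo^s\to\F_p$. Then $\deg_pF(f_1,\dots,f_s)$ is at most $\sum_i\deg_pf_i$, and also at most $\deg_pF\cdot\max_i\deg_pf_i$.
\end{fact}

Both bounds follow by substituting into the multilinear expansion of $F$.

\begin{claim}\label{clm:lucas}
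If $\pi$ is a power of $p$, then every $\F_p$-valued function of $|x|\bmod\pi$ has degree less than $\pi$.
\end{claim}

\begin{proof}
By Lucas's theorem, the functions $w\mapsto\binom wj\bmod p$ with $0\le j<\pi$ have period $\pi$. Their values on $0,\dots,\pi-1$ form a triangular matrix with unit diagonal, so they span all functions of period $\pi$. Finally, $\binom{|x|}{j}=\sum_{|I|=j}x^I$.
\end{proof}

\begin{claim}\label{clm:power}
Let $f$ be Boolean and $e\ge1$. Some multilinear integer polynomial of degree at most $p^{e-1}\deg_pf$ agrees with $f$ modulo $p^e$ on the cube.
\end{claim}

\begin{proof}
If an integer $F$ is congruent to $\beta\in\zo$ modulo $p$, then $F^{p^{e-1}}\equiv\beta\pmod{p^e}$. Apply this to an integer lift of the expansion of $f$, and reduce using $x_i^2=x_i$.
\end{proof}

Our upper bounds use two published theorems.

\begin{theorem}[{\cite[Sections 6 and 9]{KPS25}}]\label{thm:kps}
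Fix a finite Abelian group $A$ and $d\ge1$. Every weighted instance on $n$ Boolean variables with constraints $Q_j(x)\ne0$, where each $Q_j$ has degree at most $d$ and coefficients in $A$, has an $\eps$-sparsifier of size $\widetilde O(n^d/\eps^2)$. It can be found from the $Q_j$ in randomized polynomial time.
\end{theorem}

A \emph{chain} is a sequence of constraints $C_1,\dots,C_\ell$ such that, for each $j$, some assignment satisfies $C_j$ and none of $C_1,\dots,C_{j-1}$. The next result is needed only for Theorem~\ref{thm:class}.

\begin{theorem}[\cite{BG25}]\label{thm:bg}
A weighted instance with $M$ constraints and no chain longer than $\ell$ has an $\eps$-sparsifier of size $\ell\cdot\mathrm{polylog}(M)/\eps^2$.
\end{theorem}

\section{A Coloring Theorem for the Punctured Cube}\label{sec:color}

We prove Theorem~\ref{thm:color} by induction on the number of primes, using three lemmas. Throughout, $p_1,\dots,p_h,q$ are distinct primes and $b\ge2$ is an integer.

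\subsection{Three Building Blocks}

The first lemma iterates the construction of~\cite{BBR94}.

\begin{lemma}\label{lem:cover}
Let $\ell=b^{2h}$. There are $U,V:\zo^\ell\to\zo$ such that $U\vee V=\OR_\ell$,
\[
\deg_{p_i}U\le p_i\ell/b\quad\text{for all } i\in[h],\qquad\text{and}\qquad \deg_qV\le hq\ell/b .
\]
\end{lemma}

\begin{proof}
Let $\pi_i$ and $\pi$ be the least powers of $p_i$ and $q$ that exceed $b$. Thus $\pi_i\le p_ib$ and $\pi\le qb$. Place the variables at the leaves of a complete $b^2$-ary tree of height $h$. For a node $\nu$, let $N_\nu$ be the OR of the variables below it. At a leaf let $U_\nu=N_\nu$. At a node of height $i\ge1$ let
\[
U_\nu=\one\Big[\sum_{\mu}U_\mu\not\equiv0\pmod{\pi_i}\Big],\qquad
V_\nu=\one\Big[\sum_{\mu}N_\mu\not\equiv0\pmod{\pi}\Big],
\]
where $\mu$ ranges over the children of $\nu$. Let $U=U_{\mathrm{root}}$, and let $V$ be the OR of all the $V_\nu$.

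Both functions vanish at $0$. Suppose $V(x)=0$. We show by induction on the height that $U_\nu(x)=N_\nu(x)$ for all $\nu$. If this holds for the children of $\nu$, then the two sums above equal the same number $w\in[0,b^2]$, and $\pi\mid w$. Since $\pi$ and $\pi_i$ are coprime and $\pi\pi_i>b^2$, we have $\pi_i\mid w$ only when $w=0$. So $U_\nu(x)=N_\nu(x)$. This proves $U\vee V=\OR_\ell$.

Over $\F_{p_i}$, the gates defining $U$ have degree at most $\pi_i$ at height $i$, by Claim~\ref{clm:lucas}. At the other heights they have degree at most $b^2$. Hence $\deg_{p_i}U\le\pi_i\ell/b^2$.

If $\nu$ has $\ell_\nu$ leaves below it, then $\deg_qV_\nu\le\pi\ell_\nu/b^2$. The numbers $\ell_\nu$ sum to $\ell$ at each height. Fact~\ref{fact:compose} now gives $\deg_qV\le h\pi\ell/b^2$.
\end{proof}

The second lemma starts from the familiar fact that OR is an $\F_q$-linear combination of tests modulo $p$ (see~\cite{BST90}).

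\begin{lemma}\label{lem:basis}
Let $a$ be a positive multiple of $b^{2h}$. The space of all functions $\zo^a\to\F_q$ has a basis consisting of Boolean functions $f$ with $\deg_{p_i}f\le p_ia/b^2$ for all $i\in[h]$.
\end{lemma}

\begin{proof}
Put $s=b^2$ and $a_i=a/s^{h-i}$. We define classes $\calF_i$ of Boolean functions on $a_i$ variables. Let $\calF_0=\{0,\OR_{a_0}\}$. For $\alpha\in\F_{p_i}^s$ and $y\in\zo^s$, let $\tau_\alpha(y)=\one[\langle\alpha,y\rangle=1]$. Let $\calF_i$ consist of all functions
\[
\tau_\alpha\big(f_1(z^{(1)}),\dots,f_s(z^{(s)})\big),\qquad \alpha\in\F_{p_i}^s,\quad f_1,\dots,f_s\in\calF_{i-1},
\]
where $z^{(1)},\dots,z^{(s)}$ are disjoint blocks of $a_{i-1}$ variables. Taking $\alpha=0$ shows that $0\in\calF_i$.

Since $\deg_{p_i}\tau_\alpha<p_i$, members of $\calF_i$ have degree at most $p_ia_i/s$ over $\F_{p_i}$. Each later level multiplies the degree by at most $s$. So every member of $\calF_h$ meets all $h$ degree bounds.

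We claim that $\OR_{a_i}$ lies in the $\F_q$-span of $\calF_i$. This holds for $i=0$. Suppose $\OR_{a_{i-1}}=\sum_{f\in\calF_{i-1}}\mu_ff$. By changing the coefficient of the zero function, we may assume $\sum_f\mu_f=1$. The multilinear expansion of $\tau_\alpha$ over $\F_q$ is affine in each argument. Therefore
\[
\tau_\alpha\big(\OR(z^{(1)}),\dots,\OR(z^{(s)})\big)
=\sum_{f_1,\dots,f_s}\mu_{f_1}\cdots\mu_{f_s}\,\tau_\alpha\big(f_1(z^{(1)}),\dots,f_s(z^{(s)})\big),
\]
and the left side lies in the span of $\calF_i$. Now sum over $\alpha$. We have $\sum_\alpha\tau_\alpha(y)=p_i^{s-1}\OR(y)$, and $p_i$ is invertible in $\F_q$. This proves the claim.

The indicator of any point $z^*$ is $1-\OR_a(z\oplus z^*)$. So the constant $1$ and the functions $f(z\oplus z^*)$, with $f\in\calF_h$ and $z^*\in\zo^a$, span the whole space. Choose a basis among them.
\end{proof}

\begin{lemma}\label{lem:select}
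For every $a\ge1$ there are functions $S_\theta:\zo^{ab}\to\zo$, indexed by $\theta\in\F_{q^a}$, such that
\begin{enumerate}
\item $S_\theta(0)=1$ and $\deg_qS_\theta\le(q-1)a$ for every $\theta$;
\item for every $u\ne0$, fewer than $b$ of the values $S_\theta(u)$ equal $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\F_q^a$ linearly with $\F_{q^a}$, and read $u$ as $b$ field elements $u^{(0)},\dots,u^{(b-1)}$. Let $S_\theta(u)=\one[\sum_ju^{(j)}\theta^j=0]$. For $u\neq0$ the polynomial $\sum_ju^{(j)}X^j$ is nonzero, so it has fewer than $b$ roots. For fixed $\theta$, the test consists of $a$ equations $L_1(u)=\dots=L_a(u)=0$ that are linear over $\F_q$. Hence $S_\theta=\prod_{j=1}^a(1-L_j^{q-1})$.
\end{proof}

\subsection{Adding a Prime}

\thmcolor*

\begin{proof}
For one prime, use the constant coloring, which has degree $0$.

Suppose the theorem holds for $p_1,\dots,p_h$, and let $q=p_{h+1}$ be a new prime. Put
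\[
a=b^{h^2+1},\qquad \ell=b^{2h},\qquad k=ab\ell=b^{(h+1)^2+1}.
\]
Our target degree is $O(k/b)=O(a\ell)$. Let $\chi'$ be the coloring of $\zo^a\setminus\{0\}$ given by induction, so that $\deg_{p_i}\chi'_i=O(a/b)$ for $i\in[h]$.

Split $x\in\zo^k$ into $ab$ blocks of length $\ell$. Apply the functions $U$ and $V$ of Lemma~\ref{lem:cover} to each block, obtaining $u(x),v(x)\in\zo^{ab}$. Split $v(x)$ into $a$ groups of $b$ bits, and let $z(x)\in\zo^a$ list the ORs of the groups. Then
\begin{equation}\label{eq:origin}
x=0\iff u(x)=0\text{ and }z(x)=0 .
\end{equation}
Each bit of $u(x)$ depends on $\ell$ variables, and each bit of $z(x)$ depends on $b\ell$ variables.

Since $h^2+1\ge2h$, Lemma~\ref{lem:basis} applies to $a$. Its basis has $2^a\le q^a$ elements, so we can write it as $(f_\theta)_{\theta\in\Theta}$ for some $\Theta\subseteq\F_{q^a}$. For each $j\in[h]$, expand over $\F_q$:
\[
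\one[z\ne0\text{ and }\chi'(z)=j]=\sum_{\theta\in\Theta}\lambda_{j,\theta}f_\theta(z).
\]
With $S_\theta$ from Lemma~\ref{lem:select}, define
\[
Y_j(u,z)=\sum_{\theta\in\Theta}\lambda_{j,\theta}\,S_\theta(u)\,f_\theta(z)\in\F_q .
\]
Let $\psi(u,z)$ be the least $j\in[h]$ with $Y_j(u,z)\neq0$, or $h+1$ if there is none. Since all $S_\theta(0)=1$,
\begin{equation}\label{eq:row}
\psi(0,z)=\chi'(z)\ \text{ for }z\ne0,\qquad \psi(0,0)=h+1 .
\end{equation}
The new coloring is $\chi(x)=\psi(u(x),z(x))$ for $x\neq0$. We bound the degree of each extension.

\medskip\noindent\emph{The new prime.}
By~\eqref{eq:origin} and~\eqref{eq:row}, $\chi_{h+1}(x)=\psi(u(x),z(x))$ for all $x$, including $x=0$. The value $f_\theta(z(x))$ is a function of the $ab$ bits of $v(x)$. So Fact~\ref{fact:compose} gives
\[
\deg_q f_\theta(z(x))\le ab\cdot\deg_qV\le hq\,a\ell,\qquad \deg_qS_\theta(u(x))\le(q-1)a\ell .
\]
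Thus each $Y_j(u(x),z(x))$ has degree $O(a\ell)$. The indicator of any color is a function of $(Y_1,\dots,Y_h)\in\F_q^h$, and hence a polynomial of degree at most $h(q-1)$ in these values. Therefore $\deg_q\chi_{h+1}=O(a\ell)$.

\medskip\noindent\emph{The old primes.}
Fix $i\in[h]$. For each $u\in\zo^{ab}$ define a coloring $\rho_u$ of $\zo^a$ by
\[
\rho_0=\chi'_i,\qquad \rho_u=\psi(u,\cdot)\ \text{ for }u\ne0 .
\]
By~\eqref{eq:origin} and~\eqref{eq:row}, $\chi_i(x)=\rho_{u(x)}(z(x))$ for all $x$. In particular, both sides equal $i$ at $x=0$.

Every $\rho_u$ has degree $O(a/b)$ over $\F_{p_i}$. For $u=0$ this is the induction hypothesis. For $u\neq0$, all the values $Y_j(u,z)$ are determined by the bits $f_\theta(z)$ with $S_\theta(u)=1$. There are fewer than $b$ such bits, so $\deg_{p_i}\rho_u\le b\cdot p_ia/b^2$ by Fact~\ref{fact:compose}.

For any color $j$ we have
\[
\one[\chi_i(x)=j]=\sum_{u\in\zo^{ab}}\one[u(x)=u]\cdot\one[\rho_u(z(x))=j].
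\]
Over $\F_{p_i}$, the first factor has degree at most $ab\cdot\deg_{p_i}U\le p_i\,a\ell$. The second has degree at most $O(a/b)\cdot b\ell$. Therefore $\deg_{p_i}\chi_i=O(a\ell)$, which completes the induction.
\end{proof}

\section{Impossibility of Sparsifying Non-Separable Predicates}\label{sec:lower}

We now convert colorings into diagonal instances, starting with the lifting mentioned in Section~\ref{sec:overview}.

\begin{definition}
Let $d\ge1$. A \emph{$d$-local projection} of $P:\zo^r\to\zo$ to $\AND_k$ is a tuple of functions $M_1,\dots,M_r:\zo^k\to\zo$, each depending on at most $d$ variables, such that $P(M_1(y),\dots,M_r(y))=\AND_k(y)$.
\end{definition}

\begin{lemma}[cf.~\cite{Gro00,BGJLW25}]\label{lem:lift}
Suppose $P$ has arity $r$ and a $d$-local projection to $\AND_k$. For every $N\geq1$, $\CSP(P)$ has a diagonal instance with $N^k$ constraints on at most $rN^d$ variables, in which no constraint repeats a variable. In particular $e(P)\ge k/d$.
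\end{lemma}

\begin{proof}
Let $M_s$ depend only on the coordinates in $I_s$, where $|I_s|\le d$. Create a variable $X_{s,\sigma}$ for each $s\in[r]$ and $\sigma\in[N]^{I_s}$. For each $\alpha\in[N]^k$, apply $P$ to $(X_{s,\alpha|_{I_s}})_{s\in[r]}$.

Given $\beta\in[N]^k$, assign to $X_{s,\sigma}$ the value of $M_s$ on the bits $(\one[\sigma_i=\beta_i])_{i\in I_s}$. Constraint $\alpha$ then evaluates to $\AND_k(y)$, where $y_i=\one[\alpha_i=\beta_i]$. So it is satisfied exactly when $\alpha=\beta$.
\end{proof}

\begin{lemma}\label{lem:word}
Fix $H=H_1\times\dots\times H_h$, where $H_i$ is a nontrivial finite $p_i$-group and the $p_i$ are distinct primes. Let $t,z_1,\dots,z_h\in H$ be such that $z_i$ and $t$ have the same $i$th component, for each $i$. For every $b\geq2$, with $k=b^{h^2+1}$, there is an expression
\[
w(y)=t\cdot\prod_{s=1}^{r}g_s^{\,y^{I_s}},\qquad g_s\in H,\quad I_s\subseteq[k],\quad |I_s|\le d,
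\]
with $d=O(b^{h^2})$ and $\log r=O(b^{h^2}\log b)$, such that $w(1^k)=t$ and $w(y)\in\{z_1,\dots,z_h\}$ for every other $y\in\zo^k$.
\end{lemma}

\begin{proof}
Let $g_{ij}\in H_i$ be the $i$th component of $t^{-1}z_j$, so that $g_{jj}=1$. Take $\chi$ from Theorem~\ref{thm:color}, write $\bar y=1^k-y$, and set
\[
w(y)=t\cdot\prod_{i=1}^h\prod_{j=1}^h g_{ij}^{\one[\chi_i(\bar y)=j]}=t\cdot\prod_{i=1}^h g_{i,\chi_i(\bar y)} .
\]
If $y=1^k$, then $w(y)=t\prod_ig_{ii}=t$. Otherwise all $\chi_i(\bar y)$ equal one color $j$, and $w(y)=t\prod_ig_{ij}=z_j$.

The exponent of $g_{ij}$ matters only modulo $|H_i|$. By Claim~\ref{clm:power}, we may replace it by an integer polynomial $\sum_Ic_Iy^I$ of degree at most $d=O(k/b)$. The corresponding factor becomes $\prod_I(g_{ij}^{c_I})^{y^I}$. In total there are at most $h^2(k+1)^d$ factors.
\end{proof}

\begin{lemma}\label{lem:hard}
Suppose $Z\subseteq G$ is not separable. There is an $\eta\ge1$ such that, for all large $n$, some $(G,Z)$-predicate of arity at most $\sqrt n$ has a $d$-local projection to $\AND_k$, where
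\[
d\le\tfrac12\log n\qquad\text{and}\qquad k/d=\Omega\big((\log n/\log\log n)^{1/\eta}\big).
\]
If $G$ is nilpotent and $|G|$ has $h$ distinct prime factors, one can take $\eta=h^2$.
\end{lemma}

\begin{proof}
Let $R$ be the term at which the lower central series of $G$ stabilizes. Then $[R,G]=R$ and $G/R$ is nilpotent.

\medskip\noindent\emph{Case 1: $ZR\ne Z$.}
Here the commutator construction of~\cite{Bar89,BST90} suffices. We claim that for all $k\ge0$ and $\sigma\in R$ there is a product $w_{k,\sigma}(y)$ that equals $\sigma$ at $y=1^k$ and equals $1$ elsewhere on $\zo^k$. It has at most $(4|G|)^k$ factors, each a constant or of the form $g^{y_i}$.

For $k=0$, take the constant $\sigma$. For $k\ge1$, use $[R,G]=R$ to write $\sigma=\prod_j[\sigma_j,g_j]$ with $\sigma_j\in R$ and $g_j\in G$. A shortest such product has at most $|G|$ terms. Then $w_{k,\sigma}=\prod_j[w_{k-1,\sigma_j},\,g_j^{y_k}]$ has the required values and length.

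Choose $z\in Z$ and $\sigma\in R$ with $z\sigma\notin Z$. The product $z\,w_{k,\sigma}(y)$ lies outside $Z$ exactly when $y=1^k$. Giving each factor its own argument, we get a $(G,Z)$-predicate with a $1$-local projection to $\AND_k$. Its arity is at most $\sqrt n$ for some $k=\Omega(\log n)$.

\medskip\noindent\emph{Case 2: $ZR=Z$.}
This case includes all nilpotent groups. Membership in $Z$ now depends only on the image in $H=G/R$, which is the direct product of its Sylow subgroups $H_1,\dots,H_h$.

Let $t\notin Z$ be an element for which the definition of separability fails. The trivial homomorphism shows that $Z\ne\emptyset$, so $H$ is nontrivial. For each $i$, the homomorphism $G\to H_i$ sends some $z_i\in Z$ to the same element as $t$. Apply Lemma~\ref{lem:word} to the images of $t,z_1,\dots,z_h$ in $H$, and lift each $g_s$ arbitrarily to $G$. The monomials $y^{I_s}$ form a $d$-local projection of the predicate $\one[t\prod_sg_s^{x_s}\notin Z]$ to $\AND_k$, and $k/d=\Omega(b)$.

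Both $d$ and $\log r$ are $O(b^{h^2}\log b)$. They are therefore at most $\frac12\log n$ for some $b=\Theta((\log n/\log\log n)^{1/h^2})$.
\end{proof}

\section{Sparsifying Predicates over Finite Groups}\label{sec:upper}

The upper bound uses the standard fact that products in a $p$-group are computed by polynomials of bounded degree over $\F_p$~\cite{BST90}.

\thmmain*

\begin{proof}
Suppose $Z$ is separable, and consider a constraint $w(x)\notin Z$ with $w(x)=g_0\prod_sg_s^{x_{i_s}}$. For each $t\notin Z$, fix a homomorphism $\varphi$ onto a $p$-group $H$ with $\varphi(t)\notin\varphi(Z)$, where $p=p_t$. In the group algebra $\F_p[H]$,
\[
\varphi(w(x))=\varphi(g_0)\prod_s\big(1+x_{i_s}(\varphi(g_s)-1)\big).
\]
The elements $\varphi(g_s)-1$ lie in the augmentation ideal $\Delta$. This ideal is nilpotent because $H$ is a $p$-group, and $\dim\Delta<|H|$, so $\Delta^{|H|}=0$. Hence the right side is a polynomial in $x$ of degree less than $d=|G|$.

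Taking the coefficient of the group element $\varphi(t)$ gives a polynomial $Q_t$ over $\F_{p_t}$ with $Q_t(x)=\one[\varphi(w(x))=\varphi(t)]$. If $w(x)\in Z$, then every $Q_t(x)$ vanishes. If $w(x)=t\notin Z$, then $Q_t(x)=1$. So the constraint is represented by the polynomial $(Q_t)_{t\notin Z}$ over $A=\prod_{t\notin Z}\Z_{p_t}$. We can compute it by multiplying in one factor at a time, since there are never more than $(n+1)^d$ monomials. Theorem~\ref{thm:kps} gives the first part.

Now suppose $Z$ is not separable. Take $\eta$ from Lemma~\ref{lem:hard}, and fix $0<\gamma<1/\eta$. Apply that lemma with $r$ in place of $n$, and pad the predicate to arity $r$ with identity elements. By Lemma~\ref{lem:lift}, its exponent is at least $k/d\ge(\log r)^\gamma$ for large $r$.

For the last assertion, apply Lemma~\ref{lem:hard} to $n$, and then Lemma~\ref{lem:lift} with $N=\lfloor n^{1/(2d)}\rfloor$. The instance uses at most $\sqrt n\cdot N^d\le n$ variables. Since $n^{1/(2d)}\ge2$, we have $N\ge n^{1/(4d)}$. So the number of constraints is at least $n^{k/(4d)}\ge n^{(\log n)^\gamma}$ for large $n$.
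\end{proof}

\thmclass*

\begin{proof}
If the $c$th term of the lower central series is nontrivial, then some iterated commutator $[g_1,\dots,g_c]$ is not $1$. In that case $[g_1^{y_1},\dots,g_c^{y_c}]\ne1$ exactly when $y=1^c$. Expanding the commutator gives a $(G,\{1\})$-predicate with a projection to $\AND_c$. This proves the lower bounds.

Suppose $G$ is nilpotent of class $c$. Consider the group $K$ of functions $\zo^n\to G$, under pointwise multiplication, that is generated by the constants and the functions $g^{x_i}$. It has at most $s=|G|(n+1)$ generators, class at most $c$, and exponent dividing $|G|$. Its $j$th lower central quotient is Abelian and is generated by at most $s^j$ commutators. Hence $\log|K|=O(n^c)$.

Each constraint has the form $w(x)\ne1$ with $w\in K$. In a chain $w_1,\dots,w_\ell$, for each $j$ there is an assignment at which $w_1,\dots,w_{j-1}$ equal $1$ and $w_j$ does not. Thus $w_j\notin\langle w_1,\dots,w_{j-1}\rangle$, and so $\ell\le\log|K|$. After merging duplicates, an instance of arity $r$ has at most $n^r$ constraints. Theorem~\ref{thm:bg} gives $e(P)\le c$.
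\end{proof}

\section{Classifying Symmetric CSPs}\label{sec:sym}

\thmsym*

\begin{proof}
Let $T$ be the threshold in the definition of the tail. By Theorem~\ref{thm:kps}, (b) implies (a).

Assume (c), with $Z=Z_1\times\dots\times Z_h$ and $q_i$ a power of $p_i$. Let $f_i(x)=\one[(|x|\bmod q_i)\notin Z_i]$. By Claim~\ref{clm:lucas}, $\deg_{p_i}f_i<m$. Let $Q$ be the part of the integer multilinear expansion of $P_{W,r}$ that has degree less than $T$. Then $Q(x)=P_{W,r}(x)$ whenever $|x|<T$. Consider the polynomials
\[
f_i\cdot Q\pmod{p_i},\qquad f_i\cdot x^I\pmod{p_i},\qquad\text{for } i\in[h]\text{ and } I\subseteq[r],\ |I|=T .
\]
If $|x|\in W$, then either every $f_i(x)$ is zero, or $|x|<T$ and $Q(x)=0$. In both cases all the polynomials vanish. If $|x|\notin W$, then (c) gives $f_i(x)=1$ for some $i$. Moreover, $Q(x)=1$ if $|x|<T$, and some $x^I$ equals $1$ otherwise. So some polynomial is nonzero. Together they form one polynomial of degree at most $m+T$ over a finite product of cyclic groups, which proves (b).

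It remains to prove the lower bound when (c) fails. First suppose that some $t\notin W$ has $(t\bmod m)\in Z$. Then $t<T$, and the integer $t+mT\sum_{i=1}^k(1-y_i)$ lies outside $W$ exactly when $y=1^k$. It is a sum of $t+mTk$ constants and literals. Padding with zeros gives a projection of $P_{W,r}$ to $\AND_k$ with $k=\Omega(r)$.

Now suppose that $Z$ is not a product set. Then some $t\notin Z$ lies in the product of the coordinate projections of $Z$. Every homomorphism from $\Z_m$ to a $p$-group factors through one of the $\Z_{q_i}$, so $Z$ is not separable. Lemma~\ref{lem:hard}, with $r$ in place of $n$, gives a sum
\[
g_0+\sum_{s=1}^{r_0}g_sM_s(y),\qquad r_0\le\sqrt r,
\]
whose residue lies outside $Z$ exactly when $y=1^k$. Choose integer representatives with $0\le g_s<m$ for $s\ge1$, and $T\le g_0<T+m$. The sum is then always at least $T$, so it lies outside $W$ exactly when $y=1^k$.

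Feed $P_{W,r}$ with $g_0$ ones, with $g_s$ copies of each $M_s$, and with zeros elsewhere. This is possible for large $r$, since $T+m(\sqrt r+1)\le r$. We obtain a $d$-local projection to $\AND_k$, and Lemma~\ref{lem:lift} gives
\begin{equation}\label{eq:symbound}
e(P_{W,r})\ge k/d=\Omega\big((\log r/\log\log r)^{1/h^2}\big).\qedhere
\end{equation}
\end{proof}

\corsix*

\begin{proof}
Apply~\eqref{eq:symbound} with $m=6$, $Z=\{0,1\}$ and $h=2$.
\end{proof}

\section{Applications Beyond Sparsification}\label{sec:apps}

\subsection{Set Systems with Restricted Intersections}

\thmsets*

\begin{proof}
The upper bound is the usual linear algebra argument~\cite{FW81,BFKS01}. Let $q$ be a power of $p$. For each member $B$ of the family, the function $\one[\sum_{i\in B}x_i\equiv t\pmod q]$ has degree less than $q$ over $\F_p$. It equals $1$ on the incidence vector of $B$ and $0$ on those of the other members. These functions are therefore linearly independent, in a space of dimension $O(n^{q-1})$.

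Otherwise write $m=q_1\cdots q_h$ with the $q_i$ powers of distinct primes, and choose $z_i\in L$ with $z_i\equiv t\pmod{q_i}$. Lemma~\ref{lem:word} gives a polynomial $w(y)=\sum_{s=0}^rg_sy^{I_s}$ over $\Z_m$, where $g_0=t$ and $I_0=\emptyset$. It equals $t$ at $1^k$ and takes values in $L$ elsewhere. Choose representatives $0\le g_s<m$. As in~\cite{Gro00}, define for each $\alpha\in[N]^k$
\[
B_\alpha=\{(s,j,\alpha|_{I_s}) : 0\le s\le r,\ 1\le j\le g_s\}.
\]
All these sets have the same size, and $|B_\alpha\cap B_\beta|\equiv w(y)\pmod m$ where $y_i=\one[\alpha_i=\beta_i]$. Since $t\notin L$, they are distinct. They form a $(t,L)$-system of size $N^k$ on at most $m(r+1)N^d$ points.

Choose $b=\Theta((\log n/\log\log n)^{1/h^2})$ so that $m(r+1)\le\sqrt n$ and $d\le\frac12\log n$, and let $N=\lfloor n^{1/(2d)}\rfloor$. There are then at most $n$ points and at least $n^{k/(4d)}=n^{\Omega(b)}$ sets.
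\end{proof}

\subsection{Compression of Satisfiability Instances}

Let $\mathrm{SAT}(G,Z)$ be the following problem: given conditions of the form $g_0\prod_sg_s^{x_{i_s}}\in Z$ on $n$ Boolean variables, decide whether they can all hold at once. A \emph{polynomial compression} is a polynomial-time reduction to some language whose output has $\mathrm{poly}(n)$ bits. Jansen and Pieterse~\cite{JP19} used low-degree polynomials for such compressions, and used~\cite{BBR94} for lower bounds modulo composites. Our construction gives a dichotomy.

We need two standard results. First, for $k\ge3$ and $\delta>0$, $k$-SAT on $N$ variables has no compression to $O(N^{k-\delta})$ bits unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$~\cite{DvM14}. Second, suppose a set $\Gamma$ of Boolean relations is preserved by none of the following operations: the two constants, negation, binary AND, binary OR, majority and ternary XOR. Then every Boolean relation is an existentially quantified conjunction of equalities and relations from $\Gamma$~\cite{Sch78,BCRV04}.

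\begin{theorem}\label{thm:kernel}
If $Z$ is separable, then $\mathrm{SAT}(G,Z)$ has a polynomial compression. Otherwise it has none, unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$.
\end{theorem}

\begin{proof}
If $Z$ is separable, the proof of Theorem~\ref{thm:main} rewrites the conditions as polynomial equations of bounded degree over finitely many prime fields. Output a basis of the equations over each field.

Suppose $Z$ is not separable, and let $\Gamma$ consist of the zero sets of all $(G,Z)$-predicates. Since $\emptyset\ne Z\ne G$, it contains the unary relations $\{0\}$ and $\{1\}$. These rule out the constants and negation. Also, $\Gamma$ is closed under negating a coordinate, because $g^{1-x}=g(g^{-1})^x$ and constants can be moved to the front by conjugation.

By Lemma~\ref{lem:hard}, there are $E\in\Gamma$ and a $d$-local tuple $M$, with $k/d>2$ as large as we like, such that $M(y)\in E$ exactly when $y\ne1^k$. On any two coordinates, $M(1^k)$ agrees with some $M(y)\in E$. So $E$ is not a conjunction of binary relations, and hence is not preserved by majority. Since $d<k$, the tuple $M(1^k)$ is the XOR of the other $2^k-1$ tuples $M(y)$. So $E$ is not preserved by ternary XOR. After negating coordinates to make $M(1^k)$ all ones, it is the OR of the other tuples. The opposite negation makes it their AND. Thus $\Gamma$ defines every Boolean relation.

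Now take a $k$-CNF on $N$ variables. Introduce a new variable for every Boolean function of at most $d$ of the original variables, and enforce its value with a constant-size definition over $\Gamma$. Equalities are removed by merging variables. A clause holds exactly when $M(y)\in E$, where $y$ lists its negated literals, and this is a single condition on the new variables. The resulting instance of $\mathrm{SAT}(G,Z)$ is equisatisfiable and has $O(N^d)$ variables. A compression to $O(n^c)$ bits would therefore compress $k$-SAT to $O(N^{cd})$ bits. Taking $k/d>c$ finishes the proof.
\end{proof}

\begin{thebibliography}{BGJLW25}
\small

\bibitem[Bar89]{Bar89} D. A. Barrington. Bounded-width polynomial-size branching programs recognize exactly those languages in $\mathrm{NC}^1$. \emph{J. Comput. Syst. Sci.} 38, 1989.

\bibitem[BBR94]{BBR94} D. A. M. Barrington, R. Beigel and S. Rudich. Representing Boolean functions as polynomials modulo composite numbers. \emph{Computational Complexity} 4, 1994.

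\bibitem[BCG+26]{BCG26} J. Brakensiek, D. Conlon, V. Guruswami, X. He, J. Nie, M. Sankar and H.-H. H. Yu. Upper bounds for CSP non-redundancy via locally decodable codes. arXiv:2610.38664.

\bibitem[BCK20]{BCK20} C. Bessiere, C. Carbonnel and G. Katsirelos. Chain length and CSPs learnable with few queries. AAAI 2020.

\bibitem[BCRV04]{BCRV04} E. B\"ohler, N. Creignou, S. Reith and H. Vollmer. Playing with Boolean blocks, part II: Constraint satisfaction problems. \emph{SIGACT News} 35, 2004.

\bibitem[BFK\v S01]{BFKS01} L. Babai, P. Frankl, S. Kutin and D. \v Stefankovi\v c. Set systems with restricted intersections modulo prime powers. \emph{J. Combin. Theory Ser. A} 95, 2001.

\bibitem[BG25]{BG25} J. Brakensiek and V. Guruswami. Redundancy is all you need. STOC 2025.

\bibitem[BGJLW25]{BGJLW25} J. Brakensiek, V. Guruswami, B. M. P. Jansen, V. Lagerkvist and M. Wahlstr\"om. The richness of CSP non-redundancy. arXiv:2507.07942.

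\bibitem[BGP26]{BGP26} J. Brakensiek, V. Guruswami and A. Putterman. Classification of non-redundancy of Boolean predicates of arity 4. arXiv:2603.21353.

\bibitem[BK96]{BK96} A. A. Bencz\'ur and D. R. Karger. Approximating $s$-$t$ minimum cuts in $\widetilde O(n^2)$ time. STOC 1996.

\bibitem[BST90]{BST90} D. A. M. Barrington, H. Straubing and D. Th\'erien. Non-uniform automata over groups. \emph{Information and Computation} 89, 1990.

\bibitem[CKN20]{CKN20} Y. Chen, S. Khanna and A. Nagda. Near-linear size hypergraph cut sparsifiers. FOCS 2020.

\bibitem[DvM14]{DvM14} H. Dell and D. van Melkebeek. Satisfiability allows no nontrivial sparsification unless the polynomial-time hierarchy collapses. \emph{J. ACM} 61, 2014.

\bibitem[FW81]{FW81} P. Frankl and R. M. Wilson. Intersection theorems with geometric consequences. \emph{Combinatorica} 1, 1981.

\bibitem[Gro00]{Gro00} V. Grolmusz. Superpolynomial size set-systems with restricted intersections mod 6 and explicit Ramsey graphs. \emph{Combinatorica} 20, 2000.

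\bibitem[JP19]{JP19} B. M. P. Jansen and A. Pieterse. Optimal sparsification for some binary CSPs using low-degree polynomials. \emph{ACM Trans. Comput. Theory} 11, 2019.

\bibitem[KK15]{KK15} D. Kogan and R. Krauthgamer. Sketching cuts in graphs and hypergraphs. ITCS 2015.

\bibitem[KPS24]{KPS24} S. Khanna, A. Putterman and M. Sudan. Code sparsification and its applications. SODA 2024.

\bibitem[KPS25]{KPS25} S. Khanna, A. Putterman and M. Sudan. Efficient algorithms and new characterizations for CSP sparsification. STOC 2025. Section numbers refer to the arXiv version of November 2024.

\bibitem[Kut02]{Kut02} S. Kutin. Constructing large set systems with given intersection sizes modulo composite numbers. \emph{Combin. Probab. Comput.} 11, 2002.

\bibitem[Raz87]{Raz87} A. A. Razborov. Lower bounds on the size of bounded depth circuits over a complete basis with logical addition. \emph{Math. Notes} 41, 1987.

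\bibitem[Sch78]{Sch78} T. J. Schaefer. The complexity of satisfiability problems. STOC 1978.

\bibitem[Smo87]{Smo87} R. Smolensky. Algebraic methods in the theory of lower bounds for Boolean circuit complexity. STOC 1987.

\bibitem[SV26]{SV26} A. Sharma and S. Velusamy. Non-redundancy of low-arity symmetric Boolean CSPs. arXiv:2605.14007.

\bibitem[VBK22]{VBK22} N. Veldt, A. R. Benson and J. Kleinberg. Hypergraph cuts with general splitting functions. \emph{SIAM Review} 64, 2022.

\end{thebibliography}

\end{document}
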